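\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Failure of partial regularity]{Singular weak solutions away from the force and failure of partial regularity for the Navier-Stokes equations in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Caffarelli-Kohn-Nirenberg theorem, which holds in dimensions three and four, is false in every dimension $n\ge5$. Given a ball $B$ and a compact nowhere dense set $K$ of times, we construct a weak solution of arbitrarily small energy that starts from rest, satisfies the energy equality, and is driven by a force vanishing in $B$. In $B$ it is a suitable weak solution of the unforced equations. Its singular set there is exactly $B\times K$, which may have positive Lebesgue measure. The singularities are carried by small fast vortex rings. The main step is to prove that a ring of Reynolds number $R$ can travel $R^{7/10}$ times its own radius.
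\end{abstract}

\maketitle

\section{Introduction}

We study the Navier-Stokes equations with an external force, for a fluid initially at rest:
\begin{equation}\label{NS}
\left\{\begin{array}{l}
u_t-\Delta u+u\cdot\na u+\na p=f,\quad \dv u=0\qquad\text{in }\Omega\times(0,1),\\[1mm]
u|_{\pa\Omega}=0,\qquad u|_{t=0}=0.
\end{array}\right.
\end{equation}
Here $\Omega$ is $\R^n$ or a domain in it, such as the half space. The question is how singular a solution of finite energy can be in a region where $f$ vanishes.

A solution of the heat equation is smooth in such a region. For fluids this fails near a no-slip wall. Kang \cite{Kang} and Seregin and \v Sver\'ak \cite{SS} found bounded flows with unbounded normal derivative, and finite energy examples driven by a boundary flux are given in \cite{KLLT}. For every $n\ge3$, Chang and Kang \cite{CK} constructed finite energy solutions of \eqref{NS} in the half space whose gradient is unbounded at the wall, far from the support of $f$. These singularities come from the linear theory and leave the velocity bounded.

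Singularities of the velocity itself are the subject of partial regularity theory. We recall its setting.

\begin{defin}
A \emph{weak solution} of \eqref{NS} is a divergence free field $u\in L^\infty(0,1;L^2(\Omega))\cap L^2(0,1;H^1_0(\Omega))$ that satisfies the equations against all divergence free test fields in $C_c^\infty(\Omega\times[0,1))$.

Let $B$ be a ball. A pair $(u,p)$ is a \emph{suitable weak solution} in $B\times(0,1)$ if, in that cylinder, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x\cap L^3$, $p\in L^{3/2}$, the equations hold with $f=0$, and
\begin{equation}\label{LEI}
(\pa_t-\Delta)\tfrac12|u|^2+\dv\big((\tfrac12|u|^2+p)u\big)+|\na u|^2\le0
\end{equation}
in the sense of distributions. A point is \emph{singular} if $u$ is essentially unbounded in each of its neighborhoods.
\end{defin}

For $n=3$, following Scheffer \cite{Sch3}, Caffarelli, Kohn and Nirenberg \cite{CKN} proved that the singular set $S$ of a suitable weak solution has parabolic Hausdorff measure $\mathcal P^1(S)=0$. For $n=4$ one has $\mathcal P^2(S)=0$; see \cite{Sch4,DD} and, for general suitable weak solutions, \cite{DG,WW}. Both results rest on $\ep$-regularity: a solution whose scaled norms are small is bounded. Scaling suggests that $\mathcal P^{n-2}(S)=0$ for all $n$, and the stationary analogue does hold for $n=5$ \cite{Str} and $n=6$ \cite{DS}. For time-dependent solutions with $n\ge5$ it was not known, to our knowledge, whether $S$ must even be a null set.

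Our main result is that it need not be.

\begin{theo}\label{main}
Let $n\ge5$, let $B\subset\R^n$ be a ball, let $K\subset(0,1)$ be a nonempty compact set with empty interior, and let $\ep>0$. There are a force $f$ vanishing in $B\times(0,1)$, a weak solution $u\in C([0,1];L^2(\R^n))$ of \eqref{NS} in $\R^n$, and a pressure $p$ with the following properties.
\begin{itemize}
\item[(i)] The solution satisfies the energy equality, and $(u,p)$ is a suitable weak solution in $B\times(0,1)$, with equality in \eqref{LEI}.
\item[(ii)] The norms of $f$ in $L^1_tL^2_x$, of $u$ in $L^\infty_tL^2_x$ and of $\na u$ in $L^2$, taken over $\R^n\times(0,1)$, are at most $\ep$. So are the norms of $u$ in $L^3$ and of $p$ in $L^{3/2}$, taken over $B\times(0,1)$.
\item[(iii)] The singular set in $B\times(0,1)$ is exactly $B\times K$. More precisely, $u$ is bounded on $\R^n\times J$ for every compact $J\subset[0,1]\setminus K$, and $u$ is unbounded on $B'\times(t-\delta,t)$ for every ball $B'\subset B$, every $t\in K$ and every $\delta>0$.
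\end{itemize}
\end{theo}

\begin{rem}
(i) The condition $n\ge5$ is sharp, by the results just quoted.

(ii) If $K$ is a Cantor set of measure close to one, the singular set fills almost the whole volume of $B\times(0,1)$.

(iii) Both forms of $\ep$-regularity fail. The one-scale criterion fails by parts (ii) and (iii) of the theorem. The gradient criterion of \cite{CKN} fails when $|K|>0$, because $r^{2-n}\iint_{Q_r}|\na u|^2\to0$ for the parabolic cylinders $Q_r$ at almost every point.

(iv) For $K=\{\frac12\}$, the solution is regular before time $\frac12$ and blows up at that time at every point of $B$.
\end{rem}

The same behavior occurs in the setting of \cite{CK}.

\begin{theo}\label{half}
Let $n\ge5$, let $\Omega$ be the half space or any other domain in $\R^n$, let $B\Subset\Omega$ be a ball, and let $K$ be as above. There are a force $f\in L^{6/5}(\Omega\times(0,1))$, compactly supported in $(\Omega\setminus\overline B)\times(0,1)$, and a weak solution of \eqref{NS} that is suitable in $B\times(0,1)$ and singular at every point of $B\times K$.
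\end{theo}

The force may also be confined to a small set and produce singularities at all distances from it.

\begin{theo}\label{tiny}
Let $n\ge5$ and $\ep>0$. There are a force $f$ supported in the ball of radius $\ep$ about the origin, with $\|f\|_{L^1_tL^2_x}\le\ep$, and a weak solution of \eqref{NS} in $\R^n$ with the following properties. It satisfies the energy equality, vanishes for $t\le\frac12$, is smooth for $t>\frac12$, and is singular at every point of $\R^n\times\{\frac12\}$.
\end{theo}

\begin{rem}
Our forces are rough where they act, as in \cite{CK}, so the theorems do not concern blow-up from smooth data. They differ in kind from the recent three dimensional blow-up with a smooth force, due to OpenAI (see \cite{LR}): here the point is that the force is absent from a fixed cylinder around the singularities. We do not construct singular points on the wall.
\end{rem}

The mechanism is easy to describe. A vortex ring of radius $l$ and circulation $R$ has energy $R^2l^{n-2}$, speed $R/l$ and lifetime $l^2$. It can cross a unit distance if $l\gg1/R$. For $n\ge5$, and only then, this is compatible with small energy. We take $l=R^{-7/10}$, fire one such ring through $B$, bring the fluid exactly to rest by a force acting outside $B$, and repeat.

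The work lies in showing that the ring survives the flight. For $n=5$ it must travel much more than $R^{2/3}$ times its radius. Long-time descriptions of viscous rings in $\R^3$ and of planar dipoles were obtained by Gallay and \v Sver\'ak \cite{GS} and by Dolce and Gallay \cite{DoG}, using high order expansions. We use instead the principle that a ring nearly maximizes the energy, as in \cite{Ben,FT,BCM}. In our dimensions the relative vorticity obeys no maximum principle, so the vorticity shed by the ring is not controlled pointwise. We show that a thin ring outruns what it sheds, by moving weight estimates in the spirit of Martel and Merle \cite{MM}. The return to rest follows the method of Lebeau and Robbiano \cite{LeR}.

Section \ref{prelim} collects formulas for axisymmetric flows and three auxiliary lemmas. In Section \ref{props} we state three propositions on vortex rings, and we prove them in Section \ref{pfprops}. The theorems are proved in Section \ref{pfthms}, and the lemmas in the Appendix.

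\section{Preliminaries}\label{prelim}

Throughout, $n\ge5$ and $k=n-2$. We write $B_R$ for the ball of radius $R$ about the origin, $\mathbb P$ for the Leray projection, and $H^n$ for the Sobolev space of order $n$ on $\R^n$. A \emph{strong solution} is one that is continuous in time with values in $H^n$.

Let $X=(X',z)\in\R^{n-1}\times\R$, $r=|X'|$, and $x=(r,z)\in\Pi=(0,\infty)\times\R$. A field is \emph{axisymmetric} if $u=u_r(x)e_r+u_z(x)e_z$. Its vorticity is $\om=\pa_zu_r-\pa_ru_z$. For functions on $\Pi$, the operators $\na,\dv,\Delta$ are planar, and unlabeled integrals are over $\Pi$ with respect to $dr\,dz$. For an unforced flow of viscosity $\nu$ we have $\dv(r^ku)=0$ and
\begin{equation}\label{vort}
\pa_t\om+\dv(\om u)=\nu\dv\big(r^{-k}\na(r^k\om)\big).
\end{equation}
The relative vorticity $\xi=\om/r^k$ satisfies
\begin{equation}\label{xi}
\pa_t\xi+u\cdot\na\xi=\nu\Big(\Delta\xi+\frac{3k}r\pa_r\xi+\frac{2k(k-1)}{r^2}\xi\Big).
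\end{equation}
For test functions $\Phi$ that vanish on the axis, \eqref{vort} gives
\begin{equation}\label{weak}
\frac d{dt}\int\om\Phi=\int\om\,(\pa_t\Phi+u\cdot\na\Phi+\nu L\Phi),\qquad L=\Delta-\frac kr\pa_r .
\end{equation}

The velocity is $u[\om]=r^{-k}(-\pa_z\psi,\pa_r\psi)$, where $-L\psi=r^k\om$. Substituting $\psi=r^{k/2}\phi$ leads to the operator $-r^2\Delta+\frac k2(\frac k2+1)$ on the hyperbolic plane, whose Green function is a Legendre function of the second kind. For $y=(\bar r,\bar z)$ put
\[
d=|x-y|,\qquad\rho=\min(r,\bar r),\qquad s=d/\sqrt{r\bar r}.
\]
Then
\[
\psi[\om](x)=\int G(x,y)\om(y)\,dy,\qquad G=(r\bar r)^{k/2}F(s),\qquad F(s)=\tfrac1{2\pi}Q_{k/2}(1+\tfrac{s^2}2).
\]
The function $F$ is positive and decreasing. For $s\le1$ it is comparable to $\log(2/s)$, and $s|F'|\le C$. For $s\ge1$ it is comparable to $s^{-k-2}$, and $s|F'|\le CF$. Note that $r$ and $\bar r$ are comparable if $s\le1$, and that $d\ge c\max(r,\bar r)$ if $s\ge1$. Hence
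\begin{equation}\label{G}
G\le C\rho^k\log\Big(2+\frac\rho d\Big),\quad G\le C\frac{(r\bar r)^{k+1}}{d^{k+2}},\quad|\na_xG|\le\frac{Cr^k}d,\quad|\pa_zG|\le\frac{C\rho^{k+1}}{d^2}.
\end{equation}
In particular, for $\om\ge0$,
\begin{equation}\label{BS}
|u[\om](x)|\le C\int\frac{\om(y)}d\,dy,\qquad|u_r[\om](x)|\le Cr\int\frac{\om(y)}{d^2}\,dy.
\end{equation}
The circulation, impulse and energy of $\om\ge0$ are
\[
\Gamma(\om)=\int\om,\qquad P(\om)=\int r^{k+1}\om,\qquad E(\om)=\frac12\int\psi[\om]\,\om=\frac12\int|u[\om]|^2r^k.
\]
All three increase with $\om$.

For a vector field $v$ on $\Pi$, symmetrization gives
\[
\int\om\,v\cdot\na\psi[\om]=\frac12\iint H_v\,\om(x)\om(y),\qquad H_v=v(x)\cdot\na_xG+v(y)\cdot\na_yG.
\]
Differentiating $G$, we find
\[
H_v=(r\bar r)^{k/2}\Big[\frac{kF-sF'}2\Big(\frac{v_r(x)}r+\frac{v_r(y)}{\bar r}\Big)+sF'\,\frac{(x-y)\cdot(v(x)-v(y))}{d^2}\Big],
\]
and therefore
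\begin{equation}\label{H}
|H_v|\le CG\Big(\frac{|v_r(x)|}r+\frac{|v_r(y)|}{\bar r}+\frac{|v(x)-v(y)|}d\Big).
\end{equation}
For $v=r^{-k}e_r$, every term of $H_v$ is nonnegative, so
\begin{equation}\label{speed}
\int\om\,u_z[\om]\ge\frac k2\int r^{-k-1}\psi[\om]\,\om.
\end{equation}
For $v=r^{-k}(-\pa_z\Phi,\pa_r\Phi)$ we have $u[\om]\cdot\na\Phi=-v\cdot\na\psi[\om]$. If $\Phi\in C_c^\infty(\Pi)$, then $H_v=0$ unless $x$ or $y$ lies in $\supp\na\Phi$, and \eqref{H} gives
\begin{equation}\label{self}
\Big|\int\om\,u[\om]\cdot\na\Phi\Big|\le C_\Phi\int_{\supp\na\Phi}\psi[\om]\,\om.
\end{equation}

The next three lemmas are proved in the Appendix.

\begin{lemm}\label{global}
Let $u_0\in H^\infty(\R^n)$ be axisymmetric and divergence free, with $\om_0\ge0$ and $\Gamma(\om_0)<\infty$. For every $\nu>0$ the unforced solution stays in $H^\infty$ for all time. It satisfies $\om\ge0$, $\Gamma(\om(t))\le\Gamma(\om_0)$, $\frac d{dt}E(\om)=-\nu\int\om^2r^k$, and
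\begin{equation}\label{L3}
\|u\|_{L^3(\R^n)}^3\le C\big(\Gamma(\om)+\|u\|_{L^2(\R^n)}\big)\|\na u\|_{L^2(\R^n)}^2.
\end{equation}
If $\om_0$ has compact support, then $\om$ and its derivatives decay exponentially in space, and $P(\om)$ is constant.
\end{lemm}

In the next two lemmas the viscosity is one and no symmetry is assumed.

\begin{lemm}\label{smooth}
Given $\tau,\ep>0$, there is $e_0>0$ such that every unforced strong solution on $[0,\tau]$ with $\|u(0)\|_{L^2}\le e_0$ satisfies $\|u(\tau)\|_{H^n}\le\ep$.
\end{lemm}

\begin{lemm}\label{control}
Given $\tau\in(0,1]$ and $\ep>0$, there is $e_0>0$ with the following property. For every divergence free $u_0$ with $\|u_0\|_{H^n}\le e_0$, there is a force $f$ vanishing in $B_1\times(0,\tau)$ such that the strong solution with data $u_0$ satisfies $u(\tau)=0$. The norms of $u$ and $f$ in $L^\infty(0,\tau;H^n)$ are at most $\ep$.
\end{lemm}

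\section{Vortex rings in dimensions five and higher}\label{props}

Let $0<\ka\le\ka_0=1/(2k+3)$, and put
\[
b=\frac{k+(k+2)\ka}{k+1}\ge\frac34,\qquad a=2-\ka-b\ge1.
\]
Let $J_\ka$ be the best constant in the inequality
\begin{equation}\label{GN}
E(\om)\le J_\ka\,\Gamma(\om)^aP(\om)^b\,\Xi^\ka\qquad\text{for }0\le\om\le\Xi r^k.
\end{equation}
We call $\om$ \emph{$(\Xi,\ep)$-extremal} if
\[
0\le\om\le\Xi r^k,\qquad\Gamma(\om)\le1,\qquad P(\om)\le1,\qquad E(\om)\ge(1-\ep)J_\ka\Xi^\ka.
\]
The first proposition says that such a function is a thin ring, up to an error linear in $\ep$.

\begin{prop}\label{var}
Let $\ka,\ep>0$ be smaller than constants depending only on $n$. Then $c/\ka\le J_\ka\le C/\ka$, and $(\Xi,\ep)$-extremal functions exist for some $\Xi$. If $\om$ is $(\Xi,\ep)$-extremal, then $1\le\Xi\le e^{C/\ka}$. Moreover, there is a disc $\D'$ of radius $10^{-3}$, centered on the line $r=1$, such that $\om\one_{\D'}$ is $(\Xi,2\ep)$-extremal and
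\[
\Gamma(\om\one_{\D'})\ge1-4\ep,\qquad P(\om\one_{\D'})\ge1-4\ep.
\]
The constants $c$ and $C$ depend only on $n$.
\end{prop}

The second proposition is the main estimate of the paper.

\begin{prop}\label{ring}
There is $C=C(n)$ such that the following holds for all small $\nu>0$. Put
\[
T=\nu^{-7/10},\qquad m=\nu T=\nu^{3/10}.
\]
There are a smooth function $Z$ on $[0,T]$, with $Z(0)=0$ and $Z'\ge1$, and a solution $\om$ of \eqref{vort} with these properties. Let $\D=\D(t)$ be the disc of radius $\frac12$ about $(1,Z(t))$. Then $\om_0\in C_c^\infty(\D(0))$, $0\le\om_0\le C$, $\Gamma(\om_0)\le1$, and for $0\le t\le T$,
\begin{equation}\label{ringest}
\sup_{\D}|u(t)|\ge\frac1C,\qquad E\big(\om(t)\one_{\Pi\setminus\D}\big)\le Cm,\qquad\int_0^T\!\!\int\om^2r^k\le CT.
\end{equation}
\end{prop}

The third proposition gives the building block for Theorem \ref{main}.

\begin{prop}\label{pulse}
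Let $\ep>0$, let $I$ be an open interval and let $B'\subset B_1$ be a ball. There is a strong solution $(u,p)$ on $\R^n\times\R$, with viscosity one and force $f\in L^\infty_tL^2_x$, such that $f=0$ in $B_1\times\R$ and $u,p,f$ vanish for $t\notin I$. It satisfies
\[
\|f\|_{L^1_tL^2_x}+\|u\|_{L^\infty_tL^2_x}+\|\na u\|_{L^2}+\|u\|_{L^3(B_1\times I)}+\|p\|_{L^{3/2}(B_1\times I)}\le\ep
\]
and $\sup_{B'\times I}|u|\ge1/\ep$.
\end{prop}

\section{Proofs of Propositions}\label{pfprops}

\subsection{Proof of Proposition \ref{var}}

We have $F(s)\le C\ka^{-1}s^{-2\ka}$ for all $s$. The planar Hardy-Littlewood-Sobolev inequality, whose constant stays bounded as $\ka\to0$ \cite[Theorem 4.3]{LL}, gives
\[
E(\om)\le C\ka^{-1}\|r^{k/2+\ka}\om\|_{L^q(\Pi)}^2,\qquad q=\frac2{2-\ka}.
\]
Using $\om^{q-1}\le(\Xi r^k)^{q-1}$ and H\"older's inequality, we obtain $J_\ka\le C/\ka$. Testing \eqref{GN} with the indicator of the disc of radius $e^{-1/\ka}$ about $(1,0)$ gives $J_\ka\ge c/\ka$. Inequality \eqref{GN} is invariant under dilations and under multiplication by constants. An almost optimal function can thus be normalized by $\Gamma=P=1$, so extremal functions exist.

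Let $\om$ be $(\Xi,\ep)$-extremal. Then $c\ka^{-1}\Xi^\ka\le E(\om)\le J_{\ka'}\Xi^{\ka'}$ for every $\ka'\le\ka_0$. The choice $\ka'=\ka/2$ gives $\Xi\le e^{C/\ka}$. The choice $\ka'=\ka_0$ gives $\Xi\ge1$ when $\ka$ is small.

Put $E_*=J_\ka\Xi^\ka\ge c/\ka$, $\psi=\psi[\om]$, and
\[
S=\{\psi>\tfrac18E_*(1+r^{k+1})\},\qquad\Gamma(\om\one_S)=1-\alpha_1,\qquad P(\om\one_S)=1-\alpha_2.
\]
Since $(1-\alpha_1)^a(1-\alpha_2)^b\le1-\frac38(\alpha_1+\alpha_2)$, inequality \eqref{GN} yields
\[
(1-\ep)E_*\le E(\om\one_S)+\int_{\Pi\setminus S}\psi\om\le E_*\big(1-\tfrac38(\alpha_1+\alpha_2)\big)+\tfrac18E_*(\alpha_1+\alpha_2).
\]
Hence
\begin{equation}\label{S}
\alpha_1+\alpha_2\le4\ep,\qquad E(\om\one_S)\ge(1-2\ep)E_*.
\end{equation}

It remains to place $S$ in a small disc. Let $0<\delta<\frac12$ and $d_0=\Xi^{-1}(2+r)^{-k}$. We use the first bound in \eqref{G} on the sets $\{d\ge\delta\}$, $\{d_0\le d<\delta\}$ and $\{d<d_0\}$. On the last one $\om\le1/d_0$. This gives
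\[
\psi(x)\le Cr^k\log(2+r)\Big(\log\frac1\delta+\frac1\ka\int_{|y-x|<\delta}\om\Big).
\]
If $\ka$ is small in terms of $\delta$, every $x\in S$ therefore satisfies $c\le r\le C$ and $\int_{|y-x|<\delta}\om\ge c$, with $c,C$ independent of $\delta$. In particular $S$ is covered by at most $C$ discs of radius $2\delta$.

Suppose that $S$ splits into two nonempty parts at distance at least $2\delta$. Each has circulation at least $c-4\ep$, and hence impulse at least some $c'>0$. So each has impulse at most $1-c'$. Applying \eqref{GN} to each part and using $a\ge1$, we get
\[
E(\om\one_S)\le(1-c')^{3/4}E_*+C\log(1/\delta).
\]
This contradicts \eqref{S} for small $\ep$ and $\ka$. Thus $S$ has diameter at most $C\delta$, and we fix $\delta$ so that $C\delta\le10^{-4}$. By \eqref{S}, the average of $r^{k+1}$ with respect to $\om\one_S$ is $1+O(\ep)$. Hence $S$ lies in a disc $\D'$ of the required form.\qed

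\subsection{Proof of Proposition \ref{ring}}

Constants $c_0,C_0$ depend only on $n$. We fix $\ka$ so small that $1/\ka$ is large compared with them. Constants $C$ may depend on $\ka$, and constants $C_A$ also on a number $A$ chosen in Step 6. The symbol $o(\cdot)$ refers to $\nu\to0$ with $A$ fixed. We put $\lambda=\log(1/\nu)$ and $\br\zeta=1+|\zeta|$.

\smallskip
\emph{Step 1. The data and the continuity argument.}
Take a $(\Xi,\nu)$-extremal function and restrict it to the disc of Proposition \ref{var}. Mollify its relative vorticity and multiply by a constant slightly below one. We obtain a smooth $(\Xi,3\nu)$-extremal function $\om_0$, supported in a disc of radius $2\cdot10^{-3}$ centered on $r=1$. We translate it so that $\int z\om_0=0$. Let $\om$ be the solution given by Lemma \ref{global}, and let $E_*=J_\ka\Xi^\ka$. Then $c_0/\ka\le E_*\le C$.

Let $\beta$ be a smooth even function that is nonincreasing on $[0,\infty)$, equals $1$ on $[0,\frac15]$, and vanishes on $[\frac14,\infty)$. Put
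\[
\zeta=z-Z(t),\qquad\chi=\beta(r-1)\beta(\zeta),\qquad Q=\{|r-1|<\tfrac15,\ |\zeta|<\tfrac15\}.
\]
We define $Z$, through the implicit function theorem, by $Z(0)=0$ and
\begin{equation}\label{center}
\int\om\,\zeta\chi=0.
\end{equation}
Let $\D_0$ be the disc of radius $10^{-2}$ concentric with $\D$.

Let $\om_1$ solve the linear equation \eqref{vort}, with $u=u[\om]$, in the moving disc $\D$, with initial value $\om_0$ and zero boundary values. We extend it by zero. The maximum principle and \eqref{xi} give
\begin{equation}\label{om1}
0\le\om_1\le\om,\qquad\om_1\le\Xi'r^k,\qquad\Xi'=\Xi e^{8k^2m}.
\end{equation}
On $\Pi$, the function $\om_1$ solves \eqref{vort} with the source $-\sigma$, where $\sigma\ge0$ is the measure on $\pa\D$ with density $\nu|\na\om_1|$. We set
\[
\om_2=\om-\om_1,\qquad\om_*=\om_1\one_{\D_0},\qquad\varpi=\om-\om_*\ge\om_2,
\]
and write $u_i,\psi_i$ for the velocity and stream function of $\om_i$, $i=1,2,*$.

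We work on an interval $[0,t_1]\subset[0,T]$ on which
\begin{equation}\label{boot}
\Gamma(\om_*)\ge1-Am,\qquad P(\om_*)\ge1-Am,\qquad E(\om_*)\ge\tfrac12E_*.
\end{equation}
These inequalities are strict at $t=0$. They imply
\begin{equation}\label{small}
\int(1+r^{k+1})\varpi\le2Am,\qquad\int_0^{t_1}\sigma(\pa\D)\,dt\le Am.
\end{equation}
In particular $\int\om\,\pa_z(\zeta\chi)=1+o(1)$, so \eqref{center} continues to define $Z$. We shall prove that the inequalities \eqref{boot} remain strict. Then they hold on $[0,T]$.

\smallskip
\emph{Step 2. Control of logarithms.}
Let $\gamma\in C_c^\infty(0,\infty)$ be a nonnegative function of $r$ equal to $1$ on $[\frac14,2]$. Let $Y^2=\int\om^2r^k$, so that $\int_0^\infty Y^2dt\le C/\nu$. Multiplying \eqref{xi} by $\xi\gamma^4r^k$, we get
\[
\frac d{dt}\int\xi^2\gamma^4r^k+c_0\nu\|\na(\gamma^2\xi)\|_2^2\le C\nu Y^2+C\int|u|\xi^2\gamma^3.
\]
By the energy bound and the planar Sobolev inequality, the last integral is at most
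\[
C\|\xi^2\gamma^3\|_2\le C\|\na(\xi^2\gamma^3)\|_1\le CY\big(\|\na(\gamma^2\xi)\|_2+Y\big).
\]
Hence $\|\om(t)\|_{L^2(\{1/4<r<2\})}\le C/\nu$. Splitting the integral for $\psi$ at $d=\nu^3$, we conclude that
\begin{equation}\label{psi}
\psi_2\le\psi[\varpi]\le C_Am\lambda\qquad\text{on }\overline\D.
\end{equation}

Elsewhere we only use the time integral of $Y^2$. Put $\ell=\log^2(2+(1+\rho)/d)$. Distinguishing whether or not $(1+\rho)/d\le\nu^{-8}(1+\rho)^4$, we see that
\[
\ell\le C(1+\rho)\lambda^2+\frac{C\nu^4}{(1+\rho)d}\one_{\{d\le1\}}.
\]
Let $0\le w(x,y)\le\nu^{-1}(1+\rho)$ and $0\le\tilde\om\le\om$. Young's convolution inequality then gives
\begin{equation}\label{log}
\iint w\rho^k\ell\,\tilde\om(x)\tilde\om(y)\le C\lambda^2\iint w\rho^k(1+\rho)\,\tilde\om(x)\tilde\om(y)+\mathcal R.
\end{equation}
Here and below $\mathcal R$ denotes a term $C\nu^3Y^2$, so that $\int_0^\infty\mathcal R\,dt\le C\nu^2$.

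Finally, $\om_1-\om_*$ is bounded, is supported in $\overline\D$, and has circulation at most $Am$. Its velocity and stream function are therefore uniformly $o(1)$. With \eqref{G} and \eqref{BS}, this gives
\begin{equation}\label{out}
|u_1|+\psi_1\le C_0\quad\text{outside }Q,\qquad|u_1|+\psi_1\le C\quad\text{everywhere}.
\end{equation}

\smallskip
\emph{Step 3. The ring outruns what it sheds.}
We differentiate \eqref{center} using \eqref{weak}, and substitute $\om=\om_*+\varpi$. The mixed terms are at most $C_Am$, by \eqref{BS} and the boundedness of $\om_*$. The term quadratic in $\varpi$ is $o(1)$, by \eqref{self} and \eqref{psi}. Thus $(1+o(1))Z'=\int\om_*u_{*z}+o(1)$. By \eqref{speed} and \eqref{boot},
\begin{equation}\label{Z}
c_0E_*\le Z'\le C.
\end{equation}
The lower bound is as large as we wish, by the choice of $\ka$.

Let $q(r)$ be a smooth function equal to $10(r-1)^2$ for $|r-1|\le\frac12$, at least $\frac52$ elsewhere, and constant for $|r-1|\ge\frac34$. Define a bounded function $\phi$ by
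\[
\phi(0)=0,\qquad\phi'(\tau)=\frac{(\tau-\frac1{40})_+^{40}}{1+(\tau-\frac1{40})_+^{42}}.
\]
Put
\[
\varphi_\pm=\pm\phi(\pm\zeta+q(r)),\qquad\Phi_\pm=r^{k+1}\varphi_\pm,\qquad g_\pm=\pa_z\varphi_\pm\ge0,\qquad D_\pm=r^{k+1}g_\pm.
\]
These functions vanish within distance $10^{-2}$ of $\D_0$, and
\begin{equation}\label{cover}
D_++D_-\ge c_0\,r^{k+1}\br\zeta^{-2}\qquad\text{outside }Q.
\end{equation}
We claim that
\begin{equation}\label{escape}
\int_0^{t_1}\!\!\int\om D_+\le C_Am^2,\qquad\int_0^{t_1}\!\!\int\om D_-\le C_Am.
\end{equation}

Drop the sign and let $h=\nu^{1/40}$. The function $\phi'$ behaves like $(\tau-\frac1{40})_+^{40}$ for $\tau\le1$ and like $\tau^{-2}$ for $\tau\ge1$. It follows that
\begin{gather}
|\na\varphi|\le C_0g,\qquad|\varphi|\le C_0\br\zeta^2g,\label{w1}\\
|\varphi(x)-\varphi(y)|\le C_0(d+d^2)(g(x)+g(y)),\label{w2}\\
|\na\varphi(y)|+|\na^2\varphi(y)|\le C_0h^{-1}(g(x)+\nu)\qquad\text{if }d\le h.\label{w3}
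\end{gather}
By \eqref{BS} and \eqref{w1}, we have $|u_*\cdot\na\Phi|\le C_0D$. Also $|L\Phi|\le C_0r^{k+1}$. So \eqref{weak} and \eqref{small} give
\begin{equation}\label{mono}
\frac d{dt}\int\om\Phi\le-(Z'-C_0)\int\om D+C_A\nu m+\iint|H_v|\,\varpi(x)\varpi(y),
\end{equation}
where $v=(k+1)\varphi\,e_z+r(-\pa_z\varphi,\pa_r\varphi)$.

Consider first the pairs with $d\ge h$. The first part of $v$ contributes $(k+1)(\varphi(x)-\varphi(y))\pa_zG$ to $H_v$. By \eqref{G}, \eqref{w1} and \eqref{w2},
\[
|H_v|\le Ch^{-1}(D(x)+D(y)).
\]
These pairs contribute at most $C_Ah^{-1}m\int\om D\le\frac12\int\om D$.

For $d\le h$, the bounds \eqref{H} and \eqref{w3} give
\[
|H_v|\le Ch^{-1}(1+\rho)(g(x)+\nu)\rho^k\ell.
\]
We use \eqref{log} and \eqref{small}, and note that $C_Ah^{-1}\lambda^2m\le\nu^{1/4}$. These pairs contribute at most
\[
\nu^{1/4}\int(g+\nu)r^k\varpi+\mathcal R\le\frac12\int\om D+C_A\nu m+\mathcal R.
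\]
The last step uses $\nu^{1/4}r^k\le\frac12r^{k+1}+C\nu$, which holds because $k\ge3$.

By \eqref{Z}, inequality \eqref{mono} now becomes
\[
\frac d{dt}\int\om\Phi+\int\om D\le C_A\nu m+\mathcal R.
\]
Initially $\int\om\Phi_\pm=0$. At time $t_1$ we have $\int\om\Phi_+\ge0$ and $\int\om\Phi_-\ge-C_Am$. Integration in time proves \eqref{escape}.

\smallskip
\emph{Step 4. Little vorticity returns to the core.}
Let $N(t)=\int\om_2\chi$. Since $\chi$ is supported inside $\D$, we have $N(0)=0$ and
\[
N'=\int\om_2(u_1-Z'e_z)\cdot\na\chi+\int\om_2u_2\cdot\na\chi+\nu\int\om_2L\chi.
\]
Where $\zeta<0$, we have $(u_{1z}-Z')\pa_z\chi\le0$ by \eqref{out} and \eqref{Z}. The rest of $(u_1-Z'e_z)\cdot\na\chi$ is supported where $\zeta+q(r)\ge\frac3{20}$, and so is at most $CD_+$. By \eqref{self}, \eqref{psi} and \eqref{cover},
\[
N'\le C\int\om D_++C_Am\lambda\int\om(D_++D_-).
\]
Thus \eqref{escape} gives
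\begin{equation}\label{N}
\int_Q\om_2\le N\le C_Am^2\lambda.
\end{equation}

\smallskip
\emph{Step 5. The ring keeps its energy.}
The function $\om_2$ solves \eqref{vort} with the source $\sigma$, and $u_2\cdot\na\psi_2=0$. Therefore
\begin{equation}\label{dE}
\frac d{dt}\big(E(\om)-E(\om_2)\big)=-\nu\int\om_1(\om+\om_2)r^k-\int\psi_2\,d\sigma-\int\om_2\,u_1\cdot\na\psi_2.
\end{equation}
The first term is $O(\nu)$, independently of $A$. The time integral of the second is $o(m)$, by \eqref{small} and \eqref{psi}.

For the third term, note that $u_1$ is generated by a bounded vorticity supported in $\overline\D$. By the Biot-Savart law in $\R^n$ it is log-Lipschitz. At distance at least $\frac14$ from $\D$ it satisfies $|u_1|+|\na u_1|+|u_{1r}|/r\le C\br\zeta^{-2}$. So \eqref{H} gives
\[
|H_{u_1}|\le CG\log(2+1/d)\big(\br\zeta^{-2}+\br{\bar\zeta}^{-2}\big)\le C\rho^k\ell\,\big(\br\zeta^{-2}+\br{\bar\zeta}^{-2}\big),
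\]
where $\bar\zeta=\bar z-Z$. We apply \eqref{log} to the pairs with both points in $Q$, and to those with both points outside $Q$. If $x\in Q$, $y\notin Q$ and $|\bar\zeta|\le2$, we apply it with $w=C\br{\bar\zeta}^{-2}$. If $x\in Q$ and $|\bar\zeta|>2$, the second bound in \eqref{G} gives $|H_{u_1}|\le C\bar r^k\br{\bar\zeta}^{-2}$ directly. Altogether,
\[
\Big|\int\om_2\,u_1\cdot\na\psi_2\Big|\le C\lambda^2N^2+C_A\lambda^2m\int_{\Pi\setminus Q}r^k\br\zeta^{-2}\om+\mathcal R.
\]
By H\"older's inequality, \eqref{small}, \eqref{cover} and \eqref{escape},
\[
\int_0^{t_1}\!\!\int_{\Pi\setminus Q}r^k\br\zeta^{-2}\om\le C_A(Tm)^{\frac1{k+1}}m^{\frac k{k+1}}\le C_AT^{1/4}m.
\]
With \eqref{N}, the time integral of the third term in \eqref{dE} is at most
\[
C_A\lambda^4\big(Tm^4+T^{1/4}m^2\big)=C_A\lambda^4\big(\nu^{1/2}+\nu^{17/40}\big)=o(m).
\]
Hence, for small $\nu$ and with $C$ independent of $A$,
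\begin{equation}\label{keep}
E(\om_1)+\int\psi_1\om_2=E(\om)-E(\om_2)\ge E_*-Cm.
\end{equation}

\smallskip
\emph{Step 6. Conclusion.}
Let $\alpha=1-\Gamma(\om_1)\ge\Gamma(\om_2)$. By \eqref{out} and \eqref{N}, and by \eqref{GN} and \eqref{om1},
\[
\int\psi_1\om_2\le C_0\alpha+o(m),\qquad E(\om_1)\le(1-\alpha)E_*+Cm.
\]
Since $E_*\ge2C_0$, inequality \eqref{keep} gives first $\alpha\le Cm$ and then $E(\om_1)\ge E_*-Cm$. So $\om_1$ is $(\Xi',Cm)$-extremal. Proposition \ref{var} provides a disc $\D'$ with
\[
\Gamma(\om_1\one_{\D'})\ge1-C_1m,\qquad P(\om_1\one_{\D'})\ge1-C_1m,\qquad E(\om_1\one_{\D'})\ge(1-C_1m)E_*,
\]
where $C_1$ is independent of $A$. This disc meets $\D_0$, since both carry almost all the circulation. Hence $\chi=1$ on $\D'$, and \eqref{center} shows that its center has $|\zeta|\le10^{-3}+Cm$. Thus $\D'\subset\D_0$. With $A=2C_1$ the inequalities \eqref{boot} are strict, and so they hold on $[0,T]$.

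The first estimate in \eqref{ringest} follows from $\frac12\le\int\om\chi=\int(u_z\pa_r\chi-u_r\pa_z\chi)$. The other two follow from \eqref{keep}, since $E(\om(t))\le E(\om_0)\le E_*$ and $\om\one_{\Pi\setminus\D}\le\om_2$.\qed

\subsection{Proof of Proposition \ref{pulse}}

We may assume that $[-\tau,3\tau]\subset I$ for some $\tau\in(0,1]$. Let $X_0$ be the center of $B'$. Fix a smooth, radial, radially nonincreasing mollifier $\varrho$ supported in $B_1$, and put $\varrho_\Lambda=\Lambda^{-n}\varrho(\cdot/\Lambda)$.

\smallskip
\emph{Flight and removal of the ring.}
Let $v$ be the velocity of Proposition \ref{ring}. Put $\Lambda=T/20$, and let $t_*\le T$ be the time at which $Z=20\Lambda$. Take a smooth cutoff with values in $[0,1]$, equal to $1$ on $\D(t_*)$ and supported in the concentric disc of radius $\frac34$. Splitting the vorticity with it, write $v(t_*)=v_c+v_o$, where $v_c$ is the velocity of the part near the ring. By \eqref{ringest}, $\|v_o\|_{L^2}^2\le Cm$. At time $t_*$ we restart the unforced flow from
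\[
v_o+\varrho_\Lambda*v_c.
\]
The field $v_c$ is harmonic away from the ring, so the velocity changes only within distance $2\Lambda$ of the ring's center.

The new field is axisymmetric, and its vorticity is nonnegative. Indeed, at $X=(r,0,\dots,0,z)$ the vorticity of $\varrho_\Lambda*v_c$ is
\[
\int_{\R^n}\varrho_\Lambda(X-W)\,\om_c(W)\frac{W_1}{|W'|}\,dW,
\]
where $\om_c$ is the vorticity of $v_c$. The reflection $W_1\mapsto-W_1$ shows that this is nonnegative. It is at most $C\Lambda^{-1-n/2}$, so its circulation is bounded. The field $v_c$ is bounded in $L^2$ and decays like the distance to the power $1-n$, so it is bounded in $L^{3/2}$. Therefore $\|\varrho_\Lambda*v_c\|_{L^2}^2\le C\Lambda^{-n/3}\le Cm$.

Lemma \ref{global} thus applies to the new data, whose energy is at most $Cm=C\nu T$. We continue to write $v$ for the resulting flow. By \eqref{ringest} and \eqref{L3},
\[
\sup_t\|v\|_{L^2}\le C,\qquad\int_0^\infty\big(\|\na v\|_{L^2}^2+\|v\|_{L^3}^3\big)\,dt\le CT.
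\]
Now define
\begin{equation}\label{scale}
u(X,t)=\frac\Lambda\nu\,v\Big(\Lambda(X-X_0+10e_z),\frac{\Lambda^2t}\nu\Big),\qquad t\ge0,
\end{equation}
and let $p=(-\Delta)^{-1}\pa_i\pa_j(u_iu_j)$. This is an unforced solution with viscosity one, except for a jump at the time $\nu t_*/\Lambda^2=o(1)$. The jump is supported within distance $2$ of $X_0+10e_z$. Scaling and the Calder\'on-Zygmund inequality give
\begin{equation}\label{gain}
\sup_t\|u\|_{L^2}^2+\int_0^\infty\!\!\int_{\R^n}\big(|\na u|^2+|u|^3+|p|^{3/2}\big)\le C\nu^{-2}\Lambda^{2-n}\le C\nu^{1/10}.
\end{equation}
When $Z=10\Lambda$, we have $|u|\ge\Lambda/(C\nu)$ at a point within distance $2/\Lambda$ of $X_0$. For small $\nu$ this is the required lower bound.

\smallskip
\emph{Return to rest.}
By \eqref{gain} and Lemma \ref{smooth}, applied on $[\tau,2\tau]$, we have $\|u(2\tau)\|_{H^n}=o(1)$. On $[2\tau,3\tau]$ we replace $u$ by the solution of Lemma \ref{control}, and afterwards by zero. On this interval $\na p=(1-\mathbb P)(f-u\cdot\na u)$, and we normalize $p$ to have mean zero on $B_1$. All the new contributions to the norms are $o(1)$.

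\smallskip
\emph{Start from rest.}
The field $U=\varrho*u(0)$ is $o(1)$ in every Sobolev norm. It differs from $u(0)$ only within distance $2$ of $X_0-10e_z$. In $B_2$ it equals $\na V$, where $V$ is harmonic and $V(0)=0$. Let $\theta$ be smooth with $\theta(-\tau)=0$ and $\theta(0)=1$, and let $\chi_1\in C_c^\infty(B_2)$ equal $1$ on $B_1$. On $[-\tau,0]$ we set
\[
u=\theta(t)U,\qquad p=-\chi_1\big(\theta'V+\tfrac12|u|^2\big),
\]
and define $f$ by the equation. In $B_1$ this is a potential flow, as in Serrin's example \cite{Ser}, so $f=0$ there. Again all the contributions are $o(1)$. Before time $-\tau$ everything is zero.

\smallskip
\emph{Removal of the jumps.}
Two jumps remain. Each is a smooth, compactly supported, divergence free field $g$ that vanishes in $B_1$ and has $\|g\|_{L^2}=o(1)$. Suppose it occurs at time $t_0$. On $(t_0,t_0+\delta)$ we subtract $(1-(t-t_0)/\delta)g$ from $u$, keep $p$, and redefine $f$ by the equation. Nothing changes in $B_1$. As $\delta\to0$, the added force has norm $\|g\|_{L^2}+O(\delta)$ in $L^1_tL^2_x$. The change in $u$ is at most $\|g\|_{L^2}$ in $L^\infty_tL^2_x$, and the change in $\na u$ tends to zero in $L^2$. Taking first $\nu$ and then $\delta$ small completes the proof.\qed

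\section{Proofs of Theorems}\label{pfthms}

\subsection{Proof of Theorem \ref{main}}

By translation and scaling we may take $B=B_1$. This changes the length of the time interval, which plays no role. Let $(B'_j)$ be a sequence in which every ball in $B_1$ with rational center and radius occurs infinitely often.

For each $j$ we choose a finite family of closed time intervals, contained in the $1/j$-neighborhood of $K$. They are to be disjoint from $K$, from each other and from all earlier intervals. We also require that $(t-1/j,t)$ contain one of them for every $t\in K$. To do so, pick for each $t\in K$ a positive time $t'\in(t-1/j,t)\setminus K$ outside the earlier intervals. This is possible because $K$ has empty interior and lies at positive distance from those intervals. Finitely many of the sets $(t',t'+1/j)$ cover $K$, and we take short intervals around the corresponding times $t'$.

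In each interval of the $j$-th family we place a solution from Proposition \ref{pulse} with target $B'_j$. We take its smallness parameter below $1/j$, and so small that the sum of all the parameters is as small as we wish. Let $(u,p,f)$ be the sum of these solutions.

The time supports are disjoint, so every partial sum is a strong solution. It therefore satisfies the energy equality, and \eqref{LEI} holds for it with equality in $B_1$. The partial sums converge in all the norms of (ii). This is enough to pass to the limit in the equations and in both equalities, which proves (i) and (ii).

A compact set of times disjoint from $K$ meets only finitely many of the intervals, so $u$ is bounded there. If $t\in K$, then $|u|$ reaches $j$ on $B'_j\times(t-1/j,t)$ for every $j$. This proves (iii).\qed

\subsection{Proof of Theorem \ref{half}}

Apply Theorem \ref{main} in a larger concentric ball $\tilde B\Subset\Omega$. The solution just constructed vanishes for $t$ near $0$ and near $1$. Choose an open annulus $\mathcal A\Subset\tilde B\setminus\overline B$ and a function $\chi\in C_c^\infty(\tilde B)$ equal to $1$ near $\overline B$, with $\supp\na\chi\subset\mathcal A$.

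Let $\mathcal B$ be the Bogovski\u\i\ operator of $\mathcal A$. For $1<q<\infty$ it is bounded from $W_0^{j,q}$ to $W_0^{j+1,q}$ for $j\ge0$, and from $(W^{1,q'})^*$ to $L^q$; see \cite{GHH}. Put $b=\mathcal B(u\cdot\na\chi)$ and $w=\chi u-b$. Then $b\in C_tH^1_x\cap L^2_tH^2_x\cap L^3$. In $\tilde B$ we have $u_t=\dv(\na u-u\otimes u)-\na p$, so $b_t\in L^{3/2}$.

The field $w$ is divergence free and compactly supported. It solves \eqref{NS} with pressure $\chi p$ and force
\[
w\cdot\na w-\chi\,u\cdot\na u-2\na\chi\cdot\na u-u\Delta\chi+p\na\chi-b_t+\Delta b.
\]
This force lies in $L^{6/5}$ and is supported in $\overline{\mathcal A}$. In $B$ the pair $(w,\chi p)$ coincides with $(u,p)$.\qed

\subsection{Proof of Theorem \ref{tiny}}

The initial velocity in Proposition \ref{ring} is $\mathbb PF_0$, where
\[
F_0=e_z\int_r^\infty\om_0(r',z)\,dr'
\]
is smooth, bounded by $C$ and supported in $B_2$. Let $B'$ be any ball, with center $X_0$. Rescale the ring as in \eqref{scale}, now with $\Lambda=T/(1+|X_0|)$, so that it starts at the origin and moves towards $X_0$. As $\nu\to0$, the rescaled $F_0$ tends to zero in $L^2$ and its support shrinks to the origin. The solution is global, and it becomes arbitrarily large in $B'$ within an arbitrarily short time.

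Starting from rest, apply the rescaled $F_0$ as a force, multiplied by a smooth approximate delta function in time. By continuous dependence in $H^n$, the resulting solution approximates the ring as closely as we wish on any bounded later time interval.

Let $t_j=\frac12+2^{-j-1}$, and let $(B'_j)$ list every rational ball in $\R^n$ infinitely often. We construct forces $f_j$ of this kind, supported in $B_\ep\times(t_j,t_{j-1})$, with $\|f_j\|_{L^1_tL^2_x}\le2^{-j}\ep$. Let $u^j$ be the solution with force $f_1+\dots+f_j$, and let $u^0=0$. Suppose that $u^{j-1}$ is strong on $[0,1]$. We choose $f_j$ so that $|u^j|$ exceeds $j$ in $B'_j\times(t_j,t_{j-1})$. By Lemma \ref{smooth} we can also make $\|u^j(t_{j-1})\|_{H^n}$ arbitrarily small. Continuous dependence then lets us arrange that $u^j$ is strong on $[0,1]$ and lies within $2^{-j}$ of $u^{j-1}$ in $C([t_{j-1},1];H^n)$.

The limit $u$ is a smooth solution on $(\frac12,1]$ with force $f=\sum f_j$, and $\|u(t)\|_{L^2}\le\int_{1/2}^t\|f\|_{L^2}$. Its extension by zero is therefore a weak solution satisfying the energy equality. Finally, $|u|$ exceeds $j-C$ in $B'_j\times(t_j,t_{j-1})$ for every $j$.\qed

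\section{Appendix}

\subsection{Proof of Lemma \ref{global}}

By scaling we take $\nu=1$. The solution stays axisymmetric, and it stays in $H^\infty$ as long as it is bounded. The function $\eta=\om/r$ is smooth and satisfies
\begin{equation}\label{eta}
\pa_t\eta+u\cdot\na\eta-(k-1)\frac{u_r}r\eta=\Delta\eta+\frac{k+2}r\pa_r\eta.
\end{equation}
This is a parabolic equation with bounded coefficients in $\R^{n+2}$. It gives $\om\ge0$, and it gives exponential decay for compactly supported data. In that case \eqref{weak} shows that $\frac d{dt}P=-(k+1)\int\om\,\pa_z\psi=0$. Testing \eqref{vort} with $\exp(-\delta\sqrt{1+|x|^2})$, applying Gronwall's lemma and letting $\delta\to0$, we get
\begin{equation}\label{loss}
\Gamma(\om(t))+(k+1)\int_0^t\!\!\int_\R\eta(0,z,t')\,dz\,dt'\le\Gamma(\om_0).
\end{equation}
Both terms on the left are invariant under the Navier-Stokes scaling.

Suppose that the solution blows up. As in \cite{KNSS}, rescale at times tending to the blow-up time and translate in $z$. We obtain solutions $u_j$, on intervals exhausting $(-\infty,0]$, with $|u_j|\le2$ and $|u_j(x_j,0)|=1$, where $x_j=(r_j,0)$. They are bounded mild solutions, so their derivatives are uniformly bounded on compact time intervals. Along a subsequence they converge near $x_j$, and we claim that the limiting vorticity is zero.

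If $r_j$ stays bounded, the limiting $\eta$ vanishes on the axis, because the time integral in \eqref{loss} converges. The strong maximum principle for \eqref{eta} then gives $\eta\equiv0$. If $r_j\to\infty$, the limiting vorticity solves $\pa_t\om+u\cdot\na\om=\Delta\om$ in $\R^2\times(-\infty,0]$, with $u$ bounded and divergence free. Nash's estimate \cite{Nash} gives $\|\om(0)\|_\infty\le C\Gamma(\om_0)/|t|$ for all $t<0$, which proves the claim.

Now \eqref{BS} gives $1=\lim|u_j(x_j,0)|\le C\Gamma(\om_0)/R$ for every $R$. This is a contradiction, so the solution is global.

It remains to prove \eqref{L3}. As a function of $X$, the quantity $|x-y|$ is the distance to a round sphere of codimension two. The average of $|x-y|^{-1}$ over any ball of radius $R$ in $\R^n$ is therefore at most $C/R$. By \eqref{BS},
\[
\|e^{\tau\Delta}u\|_\infty\le C\min\big(\Gamma(\om)\tau^{-1/2},\ \|u\|_{L^2}\tau^{-n/4}\big)\le C\tau^{-1}\big(\Gamma(\om)+\|u\|_{L^2}\big).
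\]
We conclude by Ledoux's inequality \cite{Led}, which reads
\[
\|u\|_{L^3}^3\le C\|\na u\|_{L^2}^2\sup_{\tau>0}\tau\|e^{\tau\Delta}u\|_\infty.
\]
\qed

\subsection{Proof of Lemma \ref{smooth}}

We may assume that $\ep$ is small. Data of norm at most $\ep$ in $H^n$ then generate a global strong solution $v$ whose $H^n$ norm does not increase. The difference $w=u-v$ satisfies
\[
\frac d{dt}\|w\|_{L^2}^2+2\|\na w\|_{L^2}^2\le C\|v\|_{L^n}\|\na w\|_{L^2}^2\le\|\na w\|_{L^2}^2.
\]
Suppose that $u(t_j)=v_j+w_j$, with $\|v_j\|_{H^n}\le\ep$ and $\|w_j\|_{L^2}\le e_j$. We begin with $t_0=0$ and $v_0=0$. Let $v$ be the solution starting from $v_j$. At some time $t_{j+1}\in[t_j,t_j+2^{-j-1}\tau]$ we have $\|\na w\|_{L^2}\le(2^{j+1}/\tau)^{1/2}e_j$. At that time we move the frequencies of $w$ below $e_j^{-1/(2n)}$ into $v$. The new decomposition satisfies
\[
\|v_{j+1}\|_{H^n}\le\|v_j\|_{H^n}+Ce_j^{1/2},\qquad\|w_{j+1}\|_{L^2}\le e_{j+1}:=(2^{j+1}/\tau)^{1/2}e_j^{1+1/(2n)}.
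\]
If $e_0$ is small, then $C\sum e_j^{1/2}\le\ep$, and the iteration never stops. At $t_\infty=\lim t_j\le\tau$ we have $u(t_\infty)=\lim v_j$ in $L^2$. Hence $\|u(\tau)\|_{H^n}\le\|u(t_\infty)\|_{H^n}\le\ep$.\qed

\subsection{Proof of Lemma \ref{control}}

For $N\ge1$, let $\mathsf P$ be the orthogonal projection onto the divergence free fields with Fourier support in $\overline{B_N}$. By the Logvinenko-Sereda theorem, in the form of \cite{Kov}, such fields satisfy
\[
\|g\|_{L^2(\R^n)}\le e^{CN}\|g\|_{L^2(\R^n\setminus B_2)}.
\]
Let $\chi\ge0$ be smooth, equal to $0$ on $B_1$ and to $1$ outside $B_2$. Then $\mathsf P\chi\mathsf P$ is invertible on the range of $\mathsf P$. The operator $\mathsf G=\chi(\mathsf P\chi\mathsf P)^{-1}\mathsf P$ satisfies $\mathsf P\mathsf G=\mathsf P$ and $\|\mathsf Gg\|_{H^n}\le e^{C_2N}\|g\|_{L^2}$.

Put $e_{j+1}=e_j^{5/4}$ and $\tau_j=\frac\tau5(\frac45)^j$, so that $\sum_{j\ge0}\tau_j=\tau$. Suppose that the $j$-th step starts from a state $g$ with $\|g\|_{H^n}\le e_j$, and measure time from that moment. Define $N$ by $e^{C_2N}=e_j^{-1/4}$. On $[0,\tau_j]$ apply the force
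\[
f(t)=-\frac2{\tau_j}\one_{(0,\tau_j/2)}(t)\,\mathsf Ge^{t\Delta}g.
\]
The solution $y$ of the Stokes system with this force and data $g$ satisfies $\|y\|_{H^n}\le2e_j^{3/4}$ and $\mathsf Py(\tau_j/2)=0$. By the usual contraction argument, the Navier-Stokes solution exists and differs from $y$ by at most $Ce_j^{3/2}$ in $H^n$. Thus
\[
\|u(\tau_j)\|_{H^n}\le2e_j^{3/4}e^{-N^2\tau_j/2}+Ce_j^{3/2}.
\]
Since $N^2\tau_j=c\tau\log(1/e_0)\log(1/e_j)$, the right side is at most $e_{j+1}$ when $e_0$ is small. During the step, $u$ and $f$ are bounded in $H^n$ by $Ce_j^{3/4}/\tau_j$. This bound tends to zero as $j\to\infty$, and it is at most $\ep$ for all $j$ if $e_0$ is small. Concatenating the steps proves the lemma.\qed

\end{document}
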